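# The equivariant Weyl problem in hyperbolic space and the Kojima–Mizushima–Tan conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schlenker proved that a metric of curvature $-1<K\le 0$ on a closed surface of genus at least 2, together with a conformal structure at infinity, is realized by a unique equivariant convex surface in $\mathbb H^3$. He proved the same for third fundamental forms of negative curvature. We remove both sign restrictions and obtain necessary and sufficient conditions. The method also proves the Kojima–Mizushima–Tan conjecture on circle packings, and its extension to Delaunay circle patterns.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$, with Teichmüller space $\mathcal T$. A *convex surface* is a smooth immersion $x:\tilde S\to\mathbb H^3$ with positive definite second fundamental form, equivariant under some $\rho:\pi_1S\to \mathrm{PSL}_2\mathbb C$. Its hyperbolic Gauss map develops a complex projective structure $\sigma$ on $S$. The underlying point $c\in\mathcal T$ is its *conformal structure at infinity*.

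### Previous results

Schlenker [S26, Theorems 1.2 and 1.3] proved that, for every $c$, there is a unique convex surface with a given induced metric of curvature in $(-1,0]$, and a unique one with a given third fundamental form of negative curvature. He left open the case where the curvature changes sign. Existence for constant curvature is due to Bonsante, Mondello and Schlenker [BMS]. The limit cases of pleated surfaces are theorems of Dumas–Wolf [DW] and Scannell–Wolf [SW].

The discrete counterpart is the conjecture of Kojima, Mizushima and Tan [KMT], extended to Delaunay circle patterns by Schlenker and Yarmola [SY]; see also [S26, Question 1.10]. It says that patterns with given combinatorics and angles on projective surfaces are parametrized by $\mathcal T$. The following was known.

- The map to $\mathcal T$ is proper [SY].
- The patterns form a manifold, immersed in the space of projective structures (Bonsante–Wolf [BW] for packings, Schlenker [S25] in general).
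- The analogous conjecture holds for tori (Lam [Lam]).
- The conjecture holds for packings whose nerve is a triangulation with all degrees $\equiv 2 \pmod 4$ (Bonsante–Wolf, as reported in [S25, §1.1]).

### New results

Uniqueness of surfaces is always up to isometry of $\mathbb H^3$.

**Theorem A.** *Let $h$ be a smooth metric on $S$ with curvature $>-1$, and let $c\in\mathcal T$. There is a unique convex surface with induced metric $h$ and conformal structure at infinity $c$.*

The curvature condition is necessary by the Gauss equation.

**Theorem B.** *Let $h$ be a smooth metric on $S$, and let $c\in\mathcal T$. There is a convex surface with third fundamental form $h$ and conformal structure at infinity $c$ if and only if $h$ has curvature $<1$ and all its contractible closed geodesics have length $>2\pi$. This surface is unique.*

Let $\Gamma$ be a decomposition of $S$ into polygons, with vertices of degree at least 3, whose 1-skeleton lifts to a simple graph in $\tilde S$. Following [SY], edge weights $\theta_e\in(0,\pi)$ are *admissible* if their sum is $2\pi$ around each vertex, and is $>2\pi$ along every other contractible non-backtracking closed path in the dual graph. Let $\mathcal C_{\Gamma,\theta}$ be the space of projective structures equipped with a Delaunay circle pattern with combinatorics $\Gamma$ and intersection angles $\theta$ (see §6).

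**Theorem C.** *For every admissible $(\Gamma,\theta)$, the forgetful map $\mathcal C_{\Gamma,\theta}\to\mathcal T$ is a diffeomorphism.*

A circle packing together with its dual circles is a pattern with all angles $\pi/2$. Theorem C therefore contains the Kojima–Mizushima–Tan conjecture [SY, §2].

### Method

As in [S26], we combine infinitesimal rigidity, properness and a degree computation. The main new point is rigidity. The infinitesimal isometric deformations of a convex surface form a Lagrangian subspace $L$ of a cohomology group. We must show that $L$ is transverse to the Lagrangian $\mathcal V$ of deformations fixing $c$.

We observe that $L$ *moves monotonically when the surface moves outward*. As in Sturm theory [Ar], its intersections with $\mathcal V$ cannot then be removed by a homotopy. Every convex surface lies between two negatively curved ones, so rigidity follows from Schlenker's case. A quantitative form of the monotonicity gives rigidity for ideal polyhedral surfaces, that is, for circle patterns.

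## 2. Notation and quoted results

View $\mathbb H^3$ in Minkowski space $\mathbb R^{3,1}$. For a convex surface, let $n$ be the oriented unit normal and write $dn=dx\circ B$. The null vector $\ell=x+n$ represents the Gauss map. Put
$$I=\langle dx,dx\rangle,\quad II=\langle dx,dn\rangle,\quad III=\langle dn,dn\rangle,\quad I^\#=\langle d\ell,d\ell\rangle=I+2II+III .$$
The metric $I^\#$ represents $c$. We write $K$ for the curvature of $I$.

We treat the two smooth problems together:
$$\text{Case I: }(p,\nu,h,A)=(x,n,I,B),\qquad \text{Case III: }(p,\nu,h,A)=(n,x,III,B^{-1}).$$
In both cases $d\nu=dp\circ A$, $II=h(A\cdot,\cdot)$ and $I^\#=h((1+A)\cdot,(1+A)\cdot)$. Convex surfaces with given $h$ correspond to the set $\mathcal G(h)$ of positive $h$-self-adjoint solutions of
$$d^\nabla A=0,\qquad \det A=1\pm K_h, \tag{1}$$
with the upper sign in Case I.

The oriented Euclidean plane bundle $W=\{x,n\}^\perp$ has a connection $\nabla$, obtained by projection, with curvature form $K\,\mathrm{vol}_I$. The maps $dx,dn,d\ell:TS\to W$ identify $\nabla$ with the Levi-Civita connections of $I,III,I^\#$. For a $W$-valued 1-form $a$, we write $\det a$ for the 2-form $\mathrm{vol}_W(a\,\cdot,a\,\cdot)$.

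The parallel surface $\cosh t\,x+\sinh t\,n$, for $t>0$, has principal curvatures between $\tanh t$ and $\coth t$. It has the same Gauss map and the same $W$, hence the same sign of $K$.

We use four known results.

**(Q1)** [Hu]. Let $\mathfrak g=\mathfrak{sl}_2\mathbb C$. Holonomy identifies the tangent space at $\sigma$ to the space of projective structures with $\mathcal H=H^1(S,\mathfrak g_\rho)$, of real dimension $12g-12$. Up to sign, the differential $\Pi$ of $\sigma\mapsto c$ evaluates a closed $\mathfrak g$-valued form along the developing map and takes the Dolbeault class of its $(0,1)$-part. The kernel $\mathcal V$ of $\Pi$ is a complex subspace of real dimension $6g-6$. It is represented by the forms $\psi(z)(\zeta-z)^2\partial_\zeta\,dz$, where $\psi\,dz^2$ is a holomorphic quadratic differential.

**(Q2)** [KP, La91]. A convex surface $\Sigma$ embeds in the hyperbolic end $E\cong S\times\mathbb R$ of its projective structure. Its normal exponential map identifies $S\times[0,\infty)$ with its *exterior* in $E$. The end is foliated by convex surfaces of constant curvature $k\in(-1,0)$, which move outward as $k$ increases.

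Where $\Sigma$ touches the innermost leaf that it meets, its shape operator is at most that of the leaf. So if $-1<k<\min K$, then $\Sigma$ lies strictly outside the leaf of curvature $k$. We denote such a leaf by $\Sigma^0$, its exterior by $M=S\times[0,\infty)$, and the distance to $\Sigma^0$ by $r$.

**(Q3)** [La92b, SchY, EL]. Let $h$ have constant negative curvature, and let $\lambda>0$ and $X\in\mathcal T$. There is exactly one positive self-adjoint Codazzi tensor $A$ with $\det A=\lambda^2$ such that $h(A\cdot,\cdot)$ represents $X$. It depends continuously on $(h,X)$. (The Codazzi equation says that the identity from this conformal structure to $(S,h)$ is harmonic.)

**(Q4)** [La89, Théorème D], [S96, Théorème 5.5]. Consider a sequence of immersions of a disc into $\mathbb H^3$, or of spacelike immersions into de Sitter space. Suppose that the induced metrics converge smoothly, that the 1-jets converge at a point, that the shape operators are positive with determinants bounded away from 0, and that the integrals of the mean curvature are bounded. Then a subsequence converges smoothly on compact sets.

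## 3. Infinitesimal rigidity

Identify $\mathfrak g$ with $\Lambda^2\mathbb R^{3,1}$, acting by $(u\wedge u')y=\langle u',y\rangle u-\langle u,y\rangle u'$. Identify $\Lambda^4\mathbb R^{3,1}$ with $\mathbb R$ by setting $w_1\wedge w_2\wedge\nu\wedge p=1$ for a positive orthonormal basis $w_1,w_2$ of $W$. By Poincaré duality,
$$\omega(\alpha,\beta)=\int_S\alpha\wedge\beta$$
is a symplectic form on $\mathcal H$. The forms representing $\mathcal V$ in (Q1) take values in $W\wedge\ell$, so $\mathcal V$ is Lagrangian.

Let $Z$ be the space of solutions of the linearization of (1), that is, of self-adjoint $b$ with $\operatorname{tr}(A^{-1}b)=0$ and $d^\nabla b=0$. Since $A^{-1/2}bA^{-1/2}$ is symmetric and traceless, $\det b<0$ wherever $b\ne0$. For $b\in Z$ put
$$a=dp\circ b,\qquad \alpha=a\wedge\nu .$$
The first lemma is essentially in [La92a].

**Lemma 1.**

1. *The operator $d^\nabla$ on self-adjoint $b$ with $\operatorname{tr}(A^{-1}b)=0$ is elliptic and surjective, and $\dim Z=6g-6$.*
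2. *The form $\alpha$ is closed, and $b\mapsto[\alpha]$ is an isomorphism from $Z$ onto a Lagrangian $L(\Sigma)\subset\mathcal H$.*
3. *Up to sign, $\Pi[\alpha]$ is the variation of $c$ when $\dot h=0$ and $\dot A=b$.*

*Proof.* (1) Up to rotation, $d^\nabla b$ is the divergence of the adjugate of $b$. This adjugate ranges over the symmetric tensors orthogonal to $A$. So the formal adjoint is equivalent to the operator
$$\eta\longmapsto \operatorname{sym}\nabla\eta \mod \mathbb R\, II \tag{2}$$
on real 1-forms. In an isothermal coordinate $z$ for $II$, this is $\partial_{\bar z}\eta_{\bar z}$ plus terms of order zero. It is thus a real-linear Cauchy–Riemann operator on a line bundle of degree $2-2g$. It is injective by the similarity principle, since the degree is negative. Its real index is $6-6g$ by Riemann–Roch.

(2) In an $h$-orthonormal frame $X_1,X_2$,
$$d\alpha(X_1,X_2)=da(X_1,X_2)\wedge\nu-\det A\,\operatorname{tr}(A^{-1}b)\,dp(X_1)\wedge dp(X_2).$$
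The $W$-component of $da$ vanishes because $b$ is Codazzi. Its $p$-component vanishes because $b$ is self-adjoint. Hence $d\alpha=0$.

Suppose that $\alpha=ds$ with $s$ equivariant, and write $sp=dp(Y)+\phi\nu$. As $\alpha p=0$, we have $d(sp)=s\,dp$. As $s$ is skew, this gives $\operatorname{sym}\nabla Y^\flat+\phi\,II=0$. Injectivity of (2) gives $Y=0$, and then $\phi=0$. So $s$ kills the hyperplane spanned by $p$ and $W$, which forces $s=0$ and $b=0$.

The image is isotropic because $\nu\wedge\nu=0$, and it has half the dimension of $\mathcal H$.

(3) We have $\alpha\ell=\pm a=\pm d\ell\circ(1+A)^{-1}b$. The antilinear part of $(1+A)^{-1}b$, for the complex structure of $I^\#$, is the Beltrami differential of the variation of $I^\#$. ∎

The next lemma is Schlenker's rigidity lemma [S26, §3]. We include a short form of his proof.

**Lemma 2.** *If $K\le0$, then $L(\Sigma)\cap\mathcal V=0$.*

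*Proof.* If $\Pi[\alpha]=0$, the antilinear part of $(1+A)^{-1}b$ is $\bar\partial$ of a vector field. Applying $d\ell$, we get $a-\nabla w=\phi\,d\ell$ for a section $w$ of $W$ and a complex function $\phi$. Hence $\det(a-\nabla w)\ge0$.

The mixed term in this determinant is exact, because $d^\nabla a=0$. Bochner's formula gives $2\int\det\nabla w=\int K|w|^2\mathrm{vol}_I$. Therefore
$$0\le\int\det a+\frac12\int K|w|^2\,\mathrm{vol}_I ,$$
which forces $b=0$. ∎

An *outward family* is a smooth family of convex surfaces $x_t$ with the same $\rho$ and with normal speed $\varphi=\langle\dot x,n\rangle>0$. Their Gauss maps are equivariant local diffeomorphisms for the same $\rho$, so they differ by an isotopy of $S$. Hence $\mathcal H$, $\omega$ and $\mathcal V$ do not depend on $t$. By Lemma 1, the Lagrangians $L_t$ depend smoothly on $t$.

**Lemma 3 (monotonicity).** *Along an outward family, every smooth section $\tau_t=[a_t\wedge\nu_t]$ of $L_t$ satisfies*
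$$\omega(\tau,\dot\tau)=-2\int_S\varphi\,\det a. \tag{3}$$
*This is positive when $\tau\neq0$. Moreover, after an isotopy, the metrics $h_t$ increase with $t$.*

*Proof.* Differentiating $\langle x,n\rangle=0$ shows, in both cases, that $\dot\nu\equiv\varphi p$ and $\dot p\equiv\varphi\nu$ modulo $W$. We have $\dot\alpha=\dot a\wedge\nu+a\wedge\dot\nu$, and the first term pairs to zero with $\alpha$. Hence
$$(\alpha\wedge\dot\alpha)(X_1,X_2)=2\,a(X_1)\wedge\nu\wedge a(X_2)\wedge\dot\nu=-2\varphi\,(\det a)(X_1,X_2).$$
For the last assertion, reparametrize so that $\dot p=\varphi\nu$. Then $\dot h=2\varphi\,II>0$. ∎

Call a function *strictly convex* if its Hessian is positive definite. Fix a smooth function $\chi$ that vanishes on $(-\infty,0]$ and has $\chi',\chi''>0$ on $(0,\infty)$.

**Lemma 4.** *Let $\Sigma\subset M$ be a convex surface strictly outside $\Sigma^0$. The region between $\Sigma^0$ and $\Sigma$ is a sublevel set of a convex function on $M$. For large $R$, there is a smooth family $\Sigma_{s,t}$, $(s,t)\in[0,1]^2$, of convex surfaces in $M$ such that:*

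- *for each $s$, it is an outward family from $\{r=0\}$ to $\{r=R\}$;*
- *the $\Sigma_{0,t}$ are level sets of $r$;*
- *$\Sigma$ is one of the $\Sigma_{1,t}$.*

*Proof.* The function $e^r$ is strictly convex. Let $d$ be the signed distance to $\Sigma$. Choose $\delta>0$ so that $\{d\ge-2\delta\}$ misses $\Sigma^0$ and $d$ is smooth there, with strictly convex level sets. Then $\chi(d+\delta)$ is smooth and convex on $M$, and strictly convex on $\{d>-\delta\}$.

Let $\eta$ be a cutoff function equal to 1 on $(-\infty,-\delta/2]$ and to 0 on $[-\delta/4,\infty)$. For small $\epsilon>0$,
$$F'=\chi(d+\delta)+\epsilon\,\eta(d)\,e^r$$
is strictly convex, and $\{F'\le\chi(\delta)\}=\{d\le0\}$.

Take $R$ with $\Sigma\subset\{r<R-\delta\}$. In the same way, for small $\epsilon'>0$,
$$F''=\chi(r-R+\delta)+\epsilon'\eta(r-R)F'$$
is strictly convex. It is constant on $\Sigma$, and it is an increasing function of $r$ near $r=0$ and near $r=R$.

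Put $F_s=(1-s)e^r+sF''$. The lines $\{y\}\times[0,R]$ are geodesics and $\partial_rF_s>0$ at $r=0$, so $\partial_rF_s>0$ everywhere by convexity. The level sets of $F_s$ are therefore strictly convex graphs over $S$ that foliate $\{r\le R\}$. They form the required family. ∎

**Theorem 5.** *For every convex surface $\Sigma$, in both cases, $L(\Sigma)\cap\mathcal V=0$.*

*Proof.* Put $L_{s,t}=L(\Sigma_{s,t})$. Let $J$ be the set of $s$ for which $L_{s,t}\cap\mathcal V\ne0$ for some $t$. It is closed. The level sets of $r$ have negative curvature. So Lemma 2 shows that $0\notin J$, and that no intersection occurs at $t=0$ or $t=1$.

We show that $J$ is open. Suppose that $L_{s_0,t_0}\cap\mathcal V\ne0$, and choose a Lagrangian $L'$ transverse to both subspaces. Near $(s_0,t_0)$, $L_{s,t}$ is the graph of a linear map $G_{s,t}:\mathcal V\to L'$. The symmetric form $Q_{s,t}=\omega(\cdot,G_{s,t}\cdot)$ on $\mathcal V$ has kernel $L_{s,t}\cap\mathcal V$.

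Applying (3) to $\tau=v+G_{s,t}v$ shows that $\partial_tQ_{s,t}$ is positive definite. So the ordered eigenvalues of $Q_{s,t}$ increase strictly with $t$. One of them vanishes at $(s_0,t_0)$ and changes sign there. By continuity it vanishes, at some $t$, for every $s$ near $s_0$.

Thus $J$ is empty. In particular $1\notin J$. ∎

## 4. Compactness

Call a metric *admissible* if it satisfies the hypothesis of Theorem A (Case I) or the conditions of Theorem B (Case III). In Case III, by Klingenberg's lemma, this means that $K_h<1$ and that $(\tilde S,h)$ has injectivity radius $>\pi$.

**Proposition 6.** *Let $h_j\to h$ smoothly, with $h$ admissible. Let $A_j\in\mathcal G(h_j)$ have conformal structures at infinity $c_j$ in a compact subset of $\mathcal T$. Then a subsequence of $(A_j)$ converges smoothly in $C^\infty$ to an element of $\mathcal G(h)$.*

*Proof.* Let $\Sigma_j$ be the corresponding surfaces. By (1), $\det B_j$ is bounded away from 0 and $\infty$, and the areas of the induced metrics are bounded. So we can take leaves $\Sigma_j^0$ inside $\Sigma_j$ with one fixed curvature $k$. We pass to subsequences freely.

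**Step 1: the surfaces $\Sigma_j^0$ converge.** Let $(h_j^0,A_j^0)$ be their data. The metrics $h_j^0$ have a fixed constant negative curvature, and $\det A_j^0=\lambda^2$ is a fixed constant. By Lemmas 3 and 4, $h_j^0\le h_j$ up to isotopy. So a filling system of curves has bounded $h_j^0$-length, and the $h_j^0$ stay in a compact subset of $\mathcal T$.

By Cayley–Hamilton, $(\lambda+A_j^0)^2=(2\lambda+\operatorname{tr}A_j^0)A_j^0$. So the second fundamental form of $\Sigma_j^0$ is conformal to $h_j^0((\lambda+A_j^0)\cdot,(\lambda+A_j^0)\cdot)$. This metric is uniformly bi-Lipschitz to $h_j^0((1+A_j^0)\cdot,(1+A_j^0)\cdot)$, which represents $c_j$ (compare [BMS, §6]).

The conformal classes of these second fundamental forms thus stay in a compact set too. By (Q3), the pairs $(h_j^0,A_j^0)$ converge smoothly after isotopies.

**Step 2: $R_j=\max_{\Sigma_j}r$ is bounded.** The metric of the exterior $M_j$ of $\Sigma_j^0$ dominates $\cosh^2r$ times the induced metric of $\Sigma_j^0$. Comparing areas bounds $\min_{\Sigma_j}r$. In Case I the diameter of $\Sigma_j$ is bounded, and the claim follows.

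In Case III, suppose that $R_j\to\infty$. As in [HR], the contradiction will come from a long thin tube. Let $\gamma$ be the normal geodesic from $\Sigma_j^0$, parametrized by $r$, through a point $y_j=\gamma(R_j)$ of $\Sigma_j$.

*(a) An embedded half-space.* By Step 1, a disc $U\subset\Sigma_j^0$ of fixed small radius about $\gamma(0)$ is embedded, and develops into the boundary of a convex body. So $U\times[0,\infty)$ develops injectively. Its image contains the half-space $H_j$ orthogonal to $\gamma$ at $\gamma(r_0)$, for some $r_0$ independent of $j$, because these half-spaces shrink to $\gamma(\infty)$ as $r_0\to\infty$.

Thus $H_j$ embeds isometrically in $M_j$. By Lemma 4, the part $C_j$ of $H_j$ lying inside $\Sigma_j$ is a compact convex subset of $\mathbb H^3$. It contains $\gamma([r_0,R_j])$.

*(b) A thin tube.* Cut $[r_0,R_j]$ into $\lfloor\sqrt{R_j}\rfloor$ equal intervals. Planes orthogonal to $\gamma$ cut out corresponding slabs. In one of these slabs, the area of $\Sigma_j$ tends to 0. Let $s_j$ be the midpoint of its interval. Normalize by isometries so that the oriented line $\gamma$ and the point $o=\gamma(s_j)$ are fixed.

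Every limit in $\mathbb H^3$ of points $z_j\in C_j$ lies on $\gamma$. Otherwise the triangle with vertices $z_j$ and $\gamma(s_j\pm1)$ would have area bounded below. The geodesics orthogonal to this triangle stay in the slab, and they leave $C_j$ through $\Sigma_j$. Orthogonal projection to a plane is 1-Lipschitz, so this contradicts the choice of the slab.

*(c) A short curve.* Let $\xi$ be a unit vector at $o$ with $\langle\xi,\gamma'(s_j)\rangle\ge0$. For large $j$, all the horoballs $\{-\langle\cdot,o+\xi\rangle\le1\}$ lie in the interior of $H_j$. So the unique point $x_j(\xi)$ minimizing $-\langle\cdot,o+\xi\rangle$ on $C_j$ lies on $\Sigma_j$. At that point,
$$\ell=\lambda_j(\xi)(o+\xi),\qquad \lambda_j(\xi)=-1/\langle x_j(\xi),o+\xi\rangle .$$
The map $x_j$ is a continuous section of the Gauss map. It therefore parametrizes a smooth closed disc $\Omega_j\subset\Sigma_j$, with $y_j$ in its interior, on which $I^\#=\lambda_j^2|d\xi|^2$.

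If $\xi\perp\gamma$, the horoball meets $\gamma$ only at $o$. The segment $[o,x_j(\xi)]$ lies in both the horoball and $C_j$. So (b) gives $x_j\to o$ and $\lambda_j\to1$, uniformly for $\xi\perp\gamma$. As $III\le I^\#$, the $h_j$-length $l_j$ of $\partial\Omega_j$ satisfies
$$\limsup l_j\le2\pi. \tag{4}$$

The function $u=\langle n,o\rangle$ tends to 0 on $\partial\Omega_j$, while $u(y_j)=-\sinh(R_j-s_j)\to-\infty$. Along a unit-speed geodesic of $III$,
$$n''=-n+\mu x,\qquad \mu=\langle x',n'\rangle>0, \tag{5}$$
so $u''+u<0$. On a segment of length $l<\pi$ with $u\ge-1$ at its ends, Sturm comparison gives $u\ge-1/\cos(l/2)$. Consequently every $h_j$-geodesic chord of $\Omega_j$ through $y_j$ has length at least $\pi-o(1)$.

*(d) Contradiction.* Lift $\Omega_j$ to $(\tilde S,h_j)$. For large $j$ the injectivity radius exceeds $\pi+\delta$, for a fixed $\delta>0$. Closed balls of radius $l_j/2$ are then topological discs, so any such ball containing $\partial\Omega_j$ contains $\Omega_j$. Apply this first to balls centered on $\partial\Omega_j$, and then to balls centered in $\Omega_j$. We get $\operatorname{diam}\Omega_j\le l_j/2$.

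So every geodesic through $y_j$ reaches $\partial\Omega_j$ in both directions. The resulting chords are minimizing, and their lengths tend to $\pi$.

Take two orthogonal chords through $y_j$. Let $z_1,z_2$ be the ends of the first, and let $z_3$ be the end of the second that is farther from $y_j$. The triangle $z_1z_2z_3$ has perimeter at most $l_j$. Apply deck transformations and pass to the limit, with $y_j\to y$. By (4),
$$d(z_1,z_2)=\pi,\qquad d(z_1,z_3)+d(z_3,z_2)\le\pi .$$
So $z_3$ lies on the unique minimizing geodesic from $z_1$ to $z_2$, which passes through $y$. It also lies on the orthogonal geodesic from $y$, at a distance in $[\pi/2,\pi]$. This contradicts the bound on the injectivity radius.

**Step 3: convergence.** Let $R$ bound the $R_j$. The parallel surface at distance 1 from $\Sigma_j$ has area at least $\sinh1\cosh1\int\operatorname{tr}B_j\,\mathrm{vol}_I$. Nearest-point projection from $\{r=R+1\}$ onto this parallel surface is 1-Lipschitz and surjective. So by Step 1,
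$$\int\operatorname{tr}A_j\,\mathrm{vol}_{h_j}=\int\operatorname{tr}B_j\,\mathrm{vol}_I$$
is bounded. Apply (Q4) to the maps $p_j$, normalized by isometries, on a finite family of discs covering $S$. ∎

## 5. Proofs of Theorems A and B

**Existence and uniqueness.** Let $h$ be admissible. Multiply the segment from a hyperbolic metric to $h$ by a large constant, then scale its endpoint back down to $h$. This gives a path $h_s$ of admissible metrics, which we parametrize smoothly, with $h_1=h$ and $h_0$ of constant negative curvature.

By Lemma 1(1), the implicit function theorem in Hölder spaces and elliptic regularity, the set $\{(s,A):A\in\mathcal G(h_s)\}$ is a manifold with boundary. The function $s$ is a submersion on it, and the fibers have tangent spaces $Z$.

The map $(s,A)\mapsto(s,c)\in[0,1]\times\mathcal T$ is a local diffeomorphism by Lemma 1 and Theorem 5. It is proper by Proposition 6. So it is a covering of a simply connected space. Since $\mathcal G(h_0)$ is nonempty and connected by (Q3), the covering has exactly one sheet. Thus $c:\mathcal G(h)\to\mathcal T$ is a diffeomorphism.

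**Necessity in Theorem B.** Equation (1) gives $K_h<1$. For the geodesics we adapt an argument of [HR]. Take a closed $III$-geodesic in $\tilde S$, of length $l$, with arclength $s$. Complete $x,n,n'$ to an orthonormal frame by a vector $Y$. By (5), $x'=\mu n'+\psi Y$ and $Y'=\psi x$ for some function $\psi$.

The ruled cylinder $\cosh t\,x(s)+\sinh t\,Y(s)$ has unit normal $n(s)$. Its first and second fundamental forms are
$$\mu^2\cosh^2t\,ds^2+(dt+\psi\,ds)^2\qquad\text{and}\qquad\mu\cosh t\,ds^2 .$$
Essential loops of bounded length stay in a compact set, so some closed geodesic goes once around the cylinder. It is transverse to the rulings, because they are geodesics. At unit speed, its curvature in $\mathbb H^3$ is $\mu\cosh t\,\dot s^2\le|\dot s|$, so its total curvature is at most $l$. Fenchel's inequality in $\mathbb H^3$ [BH] says that this total curvature exceeds $2\pi$. ∎

## 6. Circle patterns: infinitesimal rigidity

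### Setting

Let $\mathcal C_N$ be the manifold of isotopy classes of pairs $(\sigma,V)$, where $\sigma$ is a projective structure and $V\subset S$ has $N$ points. Its dimension is $12g-12+2N$. A *round disc* in $\tilde S$ is a set that develops homeomorphically onto a round disc.

Call $(\sigma,V)$ a *pattern* if the open round discs in $\tilde S\setminus\tilde V$ have bounded diameter, for a fixed metric on $S$. The maximal such discs with at least three points of $\tilde V$ on their boundary are the circumscribed discs $D_f$ of the faces $f$ of the Delaunay decomposition $\Gamma$. These are the Delaunay circle patterns of [SY]; in such a pattern, every empty disc lies in the union of two adjacent $D_f$. The angle $\theta_e$ is the angle between the outward normals of the two discs at the edge $e$.

Being a pattern is an open condition, and it is preserved by adding points. It holds for all sufficiently dense $V$, uniformly for $\sigma$ in a compact family.

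If a vertex $v$ is sent to $\infty$, its neighbors lie in cyclic order on a convex polygon in $\mathbb C$, the *link* of $v$. The sides of the link correspond to the faces at $v$, and its exterior angles are the $\theta_e$.

We use three known results.

**(P1)** [SY, §1]. The data $(\Gamma,\theta)$ of a pattern are admissible. For admissible data, $\mathcal C_{\Gamma,\theta}\to\mathcal T$ is proper.

**(P2)** [BS, Theorem 4]. For admissible data, $\mathcal C_{\Gamma,\theta}$ contains exactly one *Fuchsian* pattern, meaning one on a hyperbolic surface.

**(P3)** [SY, §3]. The discs $D_f$ bound a locally finite family of half-spaces $H_f\subset\tilde E$. The complement $C$ of their interiors is bounded by a convex ideal polyhedral surface with combinatorics $\Gamma$ and exterior dihedral angles $\theta$.

Let $\Delta$ be a triangulation obtained from $\Gamma$ by adding diagonals. Near $\mathcal C_{\Gamma,\theta}$ in $\mathcal C_N$, the signed angles between the oriented circumcircles of adjacent triangles define a smooth map $\theta^\Delta$. It takes values in the affine space $\mathcal A_\Delta$ of edge weights with sum $2\pi$ at each vertex. These $N$ equations are independent because the graph has odd cycles, so $\dim\mathcal A_\Delta=6g-6+2N$.

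For a nearby pattern, the Delaunay decomposition subdivides $\Gamma$. It is refined by $\Delta$ exactly when $\theta^\Delta\ge0$. This is the planar Delaunay criterion, applied in each face.

**Proposition 7.** *The map $(c,\theta^\Delta)$ to $\mathcal T\times\mathcal A_\Delta$ is a local diffeomorphism at every pattern $P\in\mathcal C_{\Gamma,\theta}$.*

*Proof.* The dimensions agree. Take a tangent vector with $\dot c=0$ and $\dot\theta^\Delta=0$.

For each lifted triangle $T$, there is a unique element of $\mathfrak{sl}_2\mathbb C$ that matches the velocities of its three developed vertices. Across an edge $e$, these elements differ by a complex multiple of the unit translation along $e$. The multiplier is, up to sign, the logarithmic derivative of the cross-ratio. It is real because $\dot\theta_e=0$.

Multiply these elements by $i$, and call the results $\kappa_T$. Then, across $e$,
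$$\kappa_T-\kappa_{T'}\in\mathbb R\,R_e , \tag{6}$$
where $R_e$ is the unit infinitesimal rotation about $e$. The family $(\kappa_T)$ is equivariant up to a cocycle whose class is $q=i\dot\sigma\in\mathcal V$. Steps 1–3 show that $q=0$, using Case I of §3.

**Step 1: representatives of $q$.** The Gauss map identifies $S\setminus V$ conformally with the outward unit normal bundle of the polyhedral surface. This bundle consists of the hyperbolic faces $f$, joined by flat strips $e\times[0,\theta_e]$. Write $(x_P,n_P)$ for the position and the normal. We measure multivectors with the Euclidean norm determined by $x_P$, and write $\|\cdot\|$ for the conformally invariant $L^2$ norm of 1-forms.

We claim that, for each $\Lambda\ge1$, the class $q$ has a bounded closed representative $\beta_\Lambda$, compactly supported in $S\setminus V$, with
$$\|\beta_\Lambda\|\le C_1\sqrt\Lambda,\qquad \|\beta_\Lambda\wedge n_P\|\le C_1e^{-\Lambda}. \tag{7}$$

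Consider a face $f$ with normal $n_f$, and fix a triangle $T_0\subset f$. By (6), the triangles of $f$ satisfy
$$\kappa_T=\kappa_{T_0}+n_f\wedge\operatorname{grad}\phi_0|_T$$
for a continuous piecewise linear function $\phi_0$ on the cone over $f$ in $n_f^\perp$.

Using a partition of unity on the Klein model of $f$, choose a smooth function $\phi$, homogeneous of degree one, that equals $\phi_0$ over the sides of $f$ and is linear near each ideal vertex. On $f$ put
$$\kappa=\kappa_{T_0}+n_f\wedge\operatorname{grad}\phi .$$
Along a side $e$ of $f$ that belongs to a triangle $T$, we have $\kappa-\kappa_T\in\mathbb RR_e$. Extend $\kappa$ across each strip by linear interpolation in the angle, making all choices equivariantly. Then $\kappa$ is locally Lipschitz and has the same cocycle as $(\kappa_T)$. Since $R_e\wedge n_P=0$ on the strip of $e$,
$$d\kappa\wedge n_P=0\quad\text{almost everywhere.}$$

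Send a vertex $v$ to $\infty$ in the upper half-space, and let $s$ be the logarithm of the height of $x_P$. Near $v$ we have $|ds|=1$, and the level curves of $s$ have bounded length. There $\kappa$ is constant on each face and depends only on the angle on each strip. Normalize $s$ so that this holds on disjoint neighborhoods $\{s\ge0\}$ of the vertices.

Let $\kappa_v$ be the value of $\kappa$ on one face near $v$. Then $\kappa-\kappa_v$ and $d\kappa$ are combinations, with bounded coefficients, of the $R_e$ for edges $e$ at $v$. These edges are vertical lines. They lie at bounded Euclidean distance from $x_P$, which lies on the vertical plane $n_P^\perp$. Rescaling by $e^{-s}$ gives
$$|R_e|=O(1),\qquad |R_e\wedge n_P|=O(e^{-s}).$$

Near each $v$, replace $\kappa$ by $\kappa_v+\eta(s-\Lambda)(\kappa-\kappa_v)$, where $\eta$ is a cutoff function decreasing from 1 to 0 on $[0,1]$. Let $\beta_\Lambda$ be the differential of the result. It represents $q$ and satisfies (7).

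**Step 2: smooth approximations.** Choose a leaf $\Sigma^0$ whose open exterior contains all the $H_f$. Let $d_f$ be the distance to $\partial H_f$ on $H_f$, extended by zero. The function $F=\sum_f\chi(d_f)$ descends to a smooth convex function on $M$, with zero set $C$. As in Lemma 4, for small $\epsilon>0$ the level set
$$\Sigma_\epsilon=\{F+\epsilon^2e^r=\epsilon\}$$
is a convex surface. The regions inside these surfaces eventually contain each point of $C$, and they lie in $\{F\le\epsilon\}$.

Parametrize $\Sigma_\epsilon$ by its Gauss map. Then $x_\epsilon(\xi)$ is the point where growing horoballs centered at $\xi$ first touch $\Sigma_\epsilon$. For $\xi\notin\tilde V$, they first touch $C$ at the single point $x_P(\xi)$. Hence $(x_\epsilon,n_\epsilon)\to(x_P,n_P)$ locally uniformly on $S\setminus V$.

**Step 3: $q=0$.** Suppose that $q\neq0$. Let $n_{\epsilon,t}$ and $L_t$ be the normal and the Lagrangian of the parallel surface at distance $t\in(0,1]$ from $\Sigma_\epsilon$. The constants below do not depend on $\epsilon$, $t$ or $\delta$.

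Put $L^0=L(\Sigma^0)$. By Theorem 5, $\mathcal H=L^0\oplus\mathcal V$, and the Lagrangian of each convex surface in $M$ is the graph of a map $G:L^0\to\mathcal V$. The form $\omega(y,Gy)$ vanishes for $\Sigma^0$, and by (3) it increases strictly along outward families. By Lemma 4 it is therefore positive definite for $L_t$.

So there is a unique element $\tau_t=y_t+q$ of $L_t$ with $y_t\in L^0$, and
$$m(t):=\omega(\tau_t,q)>0 .$$
Write $\tau_t=[a_t\wedge n_{\epsilon,t}]$. Since $\dot\tau_t\in L^0$, formula (3) gives
$$-m'(t)=\omega(\tau_t,\dot\tau_t)=-2\int\det a_t .$$

Let $k_1,k_2$ be the principal curvatures of the parallel surface. Let $(a_{ij})$ be the matrix of $d\ell^{-1}\circ a_t$ in an $I^\#$-orthonormal principal frame. The two algebraic conditions defining $Z$ read
$$(1+k_1)a_{21}=(1+k_2)a_{12},\qquad (1+k_1^{-1})a_{11}=-(1+k_2^{-1})a_{22}.$$
As $k_i^{\pm1}\in[\tanh t,\coth t]$, the two coefficients in each equation have ratio at most $\coth t$. Hence $\sum a_{ij}^2\le-2\coth t\,\det(a_{ij})$, and
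$$\|a_t\|^2\le-\coth t\;m'(t). \tag{8}$$

*A lower bound for $m(1/3)$.* Represent a basis of $\mathcal H$ by fixed closed forms that vanish near $V$. Pairing $\tau_t$ with them shows that $|\tau_t|\le C_2\|a_t\|$ for small $\epsilon$, for a fixed norm on $\mathcal H$. Since $\tau_t$ projects to $q\ne0$, the norm $\|a_t\|$ is bounded below. Integrating (8) over $[1/3,1]$ gives
$$m(1/3)\ge m_0>0,\quad\text{with $m_0$ independent of }\epsilon. \tag{9}$$

*An upper bound for $m(1/3)$.* Fix $\delta\in(0,1/3)$. For $t\in[\delta,1/3]$ put $\Lambda=\log(1/t)$. If $\epsilon$ is small enough in terms of $\delta$, Step 2 gives $|n_{\epsilon,t}-n_P|\le C_3t$ on the support of $\beta_\Lambda$. By (7),
$$m(t)=\int a_t\wedge n_{\epsilon,t}\wedge\beta_\Lambda\le C_4\,t\sqrt{\log(1/t)}\;\|a_t\| .$$
Together with (8), this gives
$$\Big(\frac1m\Big)'\ge\frac1{C_5\,t\log(1/t)},\qquad\text{so}\qquad \frac1{m(1/3)}\ge\frac{\log\log(1/\delta)-\log\log3}{C_5}.$$
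For small $\delta$ this contradicts (9). Hence $q=0$.

**Step 4: the vertices do not move.** This is the projective rigidity of [BW, S25]. We include a sign-counting proof, in the tradition of Cauchy and Dehn (see [Pak]).

Subtract a constant so that $(\kappa_T)$ is equivariant. Let $\ell_v$ be a future null vector representing a vertex $v$. By (6), $\dot\ell_v=\kappa_T\ell_v$ does not depend on the triangle $T\ni v$. Call $v$ *active* if $\dot\ell_v\neq0$.

Give the oriented edge $vw$ of $\Delta$ the sign of $\langle\dot\ell_v,\ell_w\rangle$, in $\{-1,0,1\}$. Reversing the edge reverses the sign. At an active vertex, the signs of the outgoing edges are those of a nonzero affine function on the link.

Give a corner with outgoing signs $s,s'$ the weight $|s-s'|/2$, with one exception. If the vertex is active and $s=s'=0$, the weight is $1/\pi$ times the hyperbolic angle of that corner in the Fuchsian pattern of (P2).

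The total weight at an active vertex is at most 2. Indeed, it equals 2 if the zero line of the affine function crosses the interior of the link. Otherwise it is at most 1 plus $1/\pi$ times the angle of a single face.

A triangle with a nonzero edge has total weight at least 1, which exceeds $1/\pi$ times its angle sum. For any other triangle, the total weight equals $1/\pi$ times the sum of its angles at active vertices. So if there are $N'>0$ active vertices in $S$, the total weight is both at most $2N'$ and greater than $2N'$.

Thus no vertex is active, and all $\kappa_T$ vanish. The tangent vector is zero. ∎

**Lemma 8.** *At a Fuchsian pattern, the restriction of $\theta^\Delta$ to the Fuchsian locus of $\mathcal C_N$ is a local diffeomorphism.*

*Proof.* This is the convexity argument of [BS]. The dimensions agree, so suppose that $\dot\theta^\Delta=0$. To first order each face stays inscribed in a circle, of hyperbolic radius $r_f$. Put $u_f=\log\tanh(r_f/2)$.

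The edge $e$ between $f$ and $f'$ subtends, at the center of $D_f$, the half-angle
$$\psi_e(u_{f'}-u_f)-\psi_e(u_{f'}+u_f),\qquad\text{where}\quad \psi_e'(y)=\frac{\sin\theta_e}{2(\cosh y-\cos\theta_e)}>0 .$$
These half-angles add up to $\pi$ at each center. Differentiate, multiply by $\dot u_f$ and sum over $f$. This gives
$$\sum_e\Big(\psi_e'(u_{f'}-u_f)(\dot u_{f'}-\dot u_f)^2+\psi_e'(u_{f'}+u_f)(\dot u_{f'}+\dot u_f)^2\Big)=0 .$$
So the radii are stationary, and hence so are all the edge lengths of $\Delta$. ∎

## 7. Proof of Theorem C

Locally, $\mathcal C_{\Gamma,\theta}$ is a fiber of $\theta^\Delta$. By Proposition 7, (P1) and (P2), it is a nonempty covering of $\mathcal T$. So each of its components maps diffeomorphically onto $\mathcal T$.

Call a pattern *good* if its component of $\mathcal C_{\Gamma,\theta}$ contains the Fuchsian pattern, and *bad* otherwise. We must show that all patterns are good.

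**Claim 1.** *The sets of good patterns and of bad patterns are both open in $\mathcal C_N$.*

Let $P$ be good, and join it to the Fuchsian pattern $P_F$ by a path in $\mathcal C_{\Gamma,\theta}$. Let $P_1$ be close to $P$. One of the finitely many triangulations $\Delta$ of $\Gamma$ has $\theta_1:=\theta^\Delta(P_1)\ge0$.

By Lemma 8, some Fuchsian configuration near $P_F$ has $\theta^\Delta=\theta_1$. By Proposition 7, applied along the compact path, it is joined to $P_1$ by a nearby path on which $\theta^\Delta=\theta_1$. This path consists of patterns with the same data as $P_1$. So $P_1$ is good.

Now let $P$ be bad. There is a good pattern $P'\ne P$ with the same $\Gamma,\theta,c$. For $P_1$ near $P$, Proposition 7 gives a pattern $P_1'\ne P_1$ near $P'$ with the same combinatorics, angles and conformal structure as $P_1$. The pattern $P_1'$ is good, and $c$ is injective on the good component. So $P_1$ is bad.

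**Claim 2.** *Let $P=(\sigma,V)$ be bad, and let $v$ be a vertex that occurs at most once on each face. Then $(\sigma,V\cup\{v'\})$ is bad for some $v'$ near $v$, and $v$ still occurs at most once on each face.*

Let $\mathcal N$ be the manifold of triples $(P_1,u,\epsilon)$, where $P_1\in\mathcal C_N$, $u$ is a unit vector at $v$ for the conformal hyperbolic metric, and $\epsilon\in\mathbb R$ is small. For $\epsilon>0$, adding the point $v'=\exp_v(\epsilon u)$ identifies $\mathcal N$ locally with $\mathcal C_{N+1}$.

Send $v$ to $\infty$. As $\epsilon\downarrow0$, the point $v'$ tends to infinity in a direction determined by $u$. Choose $u$ so that this direction is parallel to no side of the link. The two support lines in this direction touch the link at corners $z_1,z_2$.

Form a decomposition $\Gamma'$ as follows. Replace $v$ by $v'$ in the faces whose sides of the link are visible from $v'$, and add the triangles $vv'z_1$ and $vv'z_2$. For small $\epsilon>0$, the Delaunay decomposition subdivides $\Gamma'$. Indeed, the visible faces are those whose discs contain $v'$. The disc through $v,v',z_i$ is empty, being close to a disc strictly between the two discs at the edge $vz_i$.

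Triangulations $\Delta'$ of $\Gamma'$ correspond to triangulations $\Delta$ of $\Gamma$. The oriented circle through $v,v',z_i$ extends smoothly across $\epsilon=0$, and hence so does $\theta^{\Delta'}$. From the link we read off three facts.

- The angle of the edge $vv'$ is $\pi-w\epsilon+O(\epsilon^2)$, with $w>0$.
- At $\epsilon=0$, the angles of $vz_i$ and $v'z_i$ are positive, and their sum is the old angle of $vz_i$. They are the angles between the support line at $z_i$ and the two adjacent sides.
- At $\epsilon=0$, all other angles equal those of $\theta^\Delta$.

Consider a tangent vector to $\mathcal N$ at $\epsilon=0$ that is killed by $d\theta^{\Delta'}$. By these facts it has $\dot\epsilon=0$ and $d\theta^\Delta(\dot P_1)=0$, and it vanishes if $\dot P_1=0$. Therefore Proposition 7 and Lemma 8 also hold for $\theta^{\Delta'}$ at these points of $\mathcal N$.

Fixing the angle between $u$ and one side of the link lifts $\mathcal C_{\Gamma,\theta}$ to a subset of $\{\epsilon=0\}$ on which each $\theta^{\Delta'}$ is constant. Near this subset, the inequalities $0\le\theta^{\Delta'}<\pi$ say exactly that $\epsilon>0$ and that $\Delta'$ refines the Delaunay decomposition.

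These are the only properties used in the proof of Claim 1, so that proof applies in $\mathcal N$. It shows that patterns with $\epsilon>0$ near the lift of a good pattern are good, and then that those near the lift of $P$ are bad. The assertion about $v$ follows from the description of $\Gamma'$. This proves Claim 2.

**Conclusion.** Suppose that a bad pattern exists. Then two distinct patterns have the same $\Gamma,\theta,c$. By residual finiteness, pass to a finite cover of $S$ in which no face has a repeated vertex. On their common Riemann surface, the two patterns differ by a quadratic differential or in their vertex sets, so they remain distinct in the cover. One of the lifted patterns, say $(\sigma,V)$, is therefore bad.

Choose a path $\sigma_s$ from $\sigma$ to a Fuchsian structure. Choose a finite set $V'\supset V$ so dense that every $(\sigma_s,V')$ is a pattern. By Claim 2, we can add $|V'|-|V|$ points to $V$, one at a time, keeping the pattern bad.

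Now move the added points to $V'\setminus V$. Every configuration along the way contains $V$, so it is a pattern. Then follow the path $(\sigma_s,V')$. By Claim 1, all these patterns are bad. But the last one is Fuchsian, hence good. This contradiction proves Theorem C. ∎
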